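# Fooling Convex Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a pseudorandom generator with seed length $\mathrm{poly}(d,\log m,1/\delta)\cdot\log n$ that $\delta$-fools, under the $n$-dimensional Gaussian measure, any system of $m$ convex polynomial inequalities of degree $d$ and second-order cone constraints. To our knowledge, earlier generators for such nonlinear systems needed seed length polynomial in $m$. The generator uses only bounded independence. The main new tool is an extension of Nazarov's anticoncentration theorem from polytopes to these curved regions.

## 1 Introduction

A pseudorandom generator (PRG) for a family of sets is a small explicit sample that estimates the measure of every set in the family. For polytopes, the number $m$ of inequalities needs to enter the seed length only through $\log m$. Harsha, Klivans and Meka [HKM12] proved this for the Gaussian measure, and O'Donnell, Servedio and Tan [OST22] proved it for the Boolean cube.

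Polytopes are the feasible regions of linear programs. Beyond them lie convex quadratic programs, second-order cone programs and convex polynomial programs. One polynomial inequality is by now well understood, but the known methods pay a polynomial price for combining many. It is natural to ask whether the logarithmic dependence on $m$ comes from linearity or from convexity. We show that over Gaussian space convexity suffices.

### 1.1 Prior work on PRGs for systems of inequalities

The results for polytopes rest on anticoncentration: a random point rarely lands near the boundary. In Gaussian space this is Nazarov's $O(\sqrt{\log m})$ bound on surface area [Naz03, KOS08]. On the cube it is the Littlewood–Offord theorem for polytopes of [OST22].

For one Gaussian polynomial threshold function (PTF) of degree $d$, seed length $\mathrm{poly}(d,1/\delta)\log n$ was achieved in [OSTK21, KM22]. Diakonikolas and Kane [DK26] recently showed that $\tilde O(d^2/\delta^2)$-wise independence suffices. Yao and Zhao [YZ25] handle arbitrary functions of $m$ PTFs, at a cost polynomial in $m$. Related work treats regular positive spectrahedra over the cube [AY22], sets of low intrinsic dimension [KSV26], and the learning of intersections of quadratic PTFs [DKMRT26].

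### 1.2 This work: A PRG for convex programs

**Definition 1.1.** A *convex constraint of degree $d$* is a set
$$C=\{x\in\mathbb R^n: t(x)\ge0,\ p(x)\le0\}.$$
Here $t$ is a nonzero affine function, $p$ is a nonzero polynomial of degree at most $d$, and $p/t^s$ is convex on $\{t>0\}$ for some integer $0\le s\le d$. A *convex program* of size $m$ and degree $d$ is an intersection of $m$ such constraints.

Taking $t=1$ gives every convex polynomial inequality, including halfspaces and ellipsoids. For an affine map $y(x)$, taking $p=|y|^2-t^2$ and $s=1$ gives the second-order cone constraint $|y(x)|\le t(x)$. Taking $p=\sum_j y_j^d-t^d$ and $s=d-1$ gives $\ell_d$-norm cones for even $d$. We assume nothing about coefficients, rank or regularity.

| Reference | Class | Seed length |
|---|---|---|
| [HKM12] | $m$ halfspaces | $\mathrm{poly}(\log m,1/\delta)\log n$ |
| [CDS19] | $m$ halfspaces | $\mathrm{poly}(\log m,1/\delta)+O(\log n)$ |
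| [OSTK21, KM22] | one PTF | $\mathrm{poly}(d,1/\delta)\log n$ |
| [YZ25] | any function of $m$ PTFs | $\mathrm{poly}(m,d,1/\delta)\log n$ |
| **This work** | $m$ convex constraints | $\mathrm{poly}(d,\log m,1/\delta)\log n$ |

*Table 1: PRGs over Gaussian space.*

**Theorem 1.2 (PRG for convex programs).** There is an explicit PRG with seed length $\mathrm{poly}(d,\log m,1/\delta)\cdot\log n$ that $\delta$-fools every convex program of size $m$ and degree $d$ under the standard Gaussian measure on $\mathbb R^n$.

**Theorem 1.3 (Moments suffice).** There is $k=\mathrm{poly}(d,\log m,1/\delta)$ such that every distribution with the same moments as the standard Gaussian up to degree $k$ $\delta$-fools these programs.

Enumerating the seeds gives a deterministic algorithm that estimates the Gaussian measure of a convex program to additive error $\delta$. It makes $n^{\mathrm{poly}(d,\log m,1/\delta)}$ membership tests. The proof also yields an agnostic learner (Remark 7.3), and extends to small linear matrix inequalities and to a few nonconvex constraints (Section 8).

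Convexity cannot be dropped from Theorem 1.3. The Gauss–Hermite rule with nodes $x_1,\dots,x_m$ matches $2m-1$ moments. It never satisfies all the constraints $(x-x_j)^2\ge\varepsilon$, while a Gaussian almost always does when $\varepsilon$ is small.

**What we do not prove.** Our results concern Gaussian space, and they do not improve the Boolean generator of [OST22]. In fact Theorem 1.3 is false on the cube. There, adding a large multiple of $|x|^2-n$ makes any quadratic convex without changing its values, and parity is an intersection of $O(n)$ quadratic inequalities. Our dependence on $1/\delta$ is polynomial, and the exponents are large and unoptimized.

## 2 Overview of our proof

### 2.1 Background: the [DK26] argument for one polynomial

Diakonikolas and Kane divide space into points where $p$ is robustly positive, points where it is robustly negative, and a small remainder. They apply an averaged Ornstein–Uhlenbeck wave operator to the indicator of each part. The results are low-degree polynomials that sum to 1. Because waves travel at finite speed, each polynomial has little mass on the wrong side of $\{p=0\}$, and this can be certified by moments.

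This leakage can be made exponentially small at polynomial cost, so it survives a union bound over $m$ constraints. The remainder does not survive one. For a single polynomial, the probability of lying within distance $\rho$ of its zero set is in general of order $\rho$, so a union bound forces $\rho\approx1/m$.

### 2.2 Some key new ingredients

We therefore bound the remainder for the whole system at once.

**Theorem 2.1 (Anticoncentration for convex programs).** There is $\rho=1/\mathrm{poly}(d,\log m,1/\delta)$ such that, for every convex program $K$ of size $m$ and degree $d$, a standard Gaussian lies within distance $\rho$ of $\partial K$ with probability at most $\delta$.

We normalize each polynomial by its local size and let $M$ be the maximum of the normalized polynomials. The proof then has three steps.

**Step 1: A maximum does not linger.** For any polynomials, $M$ is rarely near 0 at points where the maximizing polynomial has a large gradient. This is a stationary version of the Itô–Tanaka formula. The kinks of a maximum have a favorable sign, as they do in the bounds of [Naz03, CCK15, Kan14] for linear functions.

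**Step 2: Convexity controls derivatives in each direction.** A convex constraint of noticeable measure has a noticeable set of deep interior points. By concentration, all but an exponentially small fraction of space is close to one of them. Markov's inequality, on the cone joining $x$ to a deep ball, then bounds every directional derivative of $p$ at $x$ in terms of $|p(x)|+|\nabla p(x)|$.

**Step 3: From directions to full tensors.** Step 1 needs Euclidean norms of the derivative tensors, which can exceed directional norms by powers of $n$. A weighted Bernstein inequality shows that this gap is exponentially unlikely to matter.

Steps 2 and 3 fail with probability at most $\delta/m$ for each constraint, which is small enough for a union bound.

## 3 Preliminaries

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$ and let $\mathbf g\sim\gamma$. Throughout, $0<\delta\le1/2$, and logarithms are natural unless a base is shown. We write $L=\Delta-x\cdot\nabla$.

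The tensor of all ordered $j$-th partial derivatives of $p$ is $\nabla^jp$. For a tensor $T$, $\|T\|$ is the Euclidean norm of its entries, and $\|T\|_{\rm op}$ is the maximum of $|T(v_1,\dots,v_j)|$ over unit vectors. For a random variable, $\|\cdot\|_q$ is the $L^q$ norm.

We use two classical bounds for a univariate polynomial $P$ of degree at most $D$. If $|P|\le1$ on $[0,1]$, then $|P'(0)|\le2D^2$ (Markov). If $|P|\le1$ on $[-1,1]$, then $|P'(0)|\le D$ (Bernstein).

**Fact 3.1 (Concentration).** If $f$ is $B$-Lipschitz, then $\Pr[|f(\mathbf g)-\mathbf Ef|\ge u]\le2e^{-u^2/2B^2}$. For every measurable set $D$, we have $\gamma(D)\cdot\Pr[\mathrm{dist}(\mathbf g,D)\ge R]\le e^{-R^2/4}$.

**Fact 3.2 ([DK26, Lemma 7]).** Let $p$ have degree at most $d$ and let $E>0$. With probability $1-O(d/E)$, we have $\|\nabla^jp(\mathbf g)\|\le E^j|p(\mathbf g)|$ for all $j\ge1$.

For $f\in L^2(\gamma)$ with Hermite components $f_j$ of degree $j$, the *wave operator* is $V_uf=\sum_j\cos(u\sqrt j)f_j$. It is a contraction of $L^2(\gamma)$ that fixes constants.

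**Fact 3.3 (Finite propagation; [vNP16], see [DK26, Lemma 3]).** If $f$ vanishes outside $S$, then $V_uf$ vanishes at almost every point whose Euclidean distance from $S$ exceeds $|u|$.

We need only a one-sided form of moment matching.

**Definition 3.4.** A random vector $\mathbf X$ is *$(k,\delta)$-dominated* if $\mathbf E[P(\mathbf X)^2]\le(1+\delta)\mathbf E[P(\mathbf g)^2]$ for every polynomial $P$ of degree at most $k$.

## 4 Our PRG

Let $\Phi$ be the standard normal distribution function. The generator takes parameters $k\ge2$ and $b$. It draws $2k$-wise independent uniform elements $\mathbf i_1,\dots,\mathbf i_n$ of $\{1,\dots,2^b\}$. Its $j$-th output coordinate is $\Phi^{-1}((\mathbf i_j-\tfrac12)2^{-b})$, computed to within $2^{-b}$. With the standard construction, the seed length is $O(k(b+\log n))$ and the running time is polynomial.

**Lemma 4.1.** For some $b=O(k\log(nk)+\log(1/\delta))$, the output is $(k,\delta)$-dominated.

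*Proof.* Couple one output coordinate $\boldsymbol\zeta$ with a standard normal $\mathbf z$ through their quantiles. Then $|\boldsymbol\zeta|\le|\mathbf z|+O(1)$ always, and $|\boldsymbol\zeta-\mathbf z|=O(2^{-b/2})$ except with probability $O(2^{-b/2})$. So their moments up to order $2k$ differ by at most $2^{-b/4}k^{O(k)}$.

Consider the Gram matrix, under the output distribution, of the orthonormal Hermite polynomials of degree at most $k$. By $2k$-wise independence, each entry is a product of at most $2k$ univariate expectations. Hence it is within $2^{-b/4}k^{O(k)}$ of the corresponding entry of the identity. The matrix has at most $(n+1)^k$ rows, so its norm is at most $1+\delta$. ∎

### 4.1 Setting of parameters

For programs of size $m$ and degree $d$, set
$$\ell=\log\frac{8md}{\delta},\qquad\tau=\frac{\delta}{10\ell},\qquad\Lambda=c_1\frac{d^{16}\ell^4}{\delta^4},\qquad k=\Big\lceil c_2\Big(\frac{d\ell\Lambda}{\tau}\Big)^2\Big\rceil,$$
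where $c_1$ and then $c_2$ are large absolute constants. Thus $k=O(d^{34}\ell^{12}/\delta^{10})$, and the seed length is $O(k^2\log(nk))$.

## 5 Normalized polynomials

For a nonzero polynomial $p$ of degree at most $d$ and a scale $\Lambda\ge1$, define
$$N_p(x)=\Big(\sum_{j=0}^d\Lambda^{-2j}\|\nabla^jp(x)\|^2\Big)^{1/2},\qquad\hat p=p/N_p.$$
The highest nonzero derivative of $p$ is constant, so $N_p>0$ everywhere. The same weighted vector of derivatives is used in [DK26]. Call $x$ *nonsingular for $p$* if
$$N_p(x)^2\le2p(x)^2+2|\nabla p(x)|^2/\Lambda^2.$$
Every point is nonsingular for an affine function.

**Lemma 5.1.**

1. $\log N_p$ is $\Lambda$-Lipschitz.
2. $|\hat p|\le1$, $|\nabla\hat p|\le2\Lambda$ and $\|\nabla^2\hat p\|\le8\Lambda^2$.
3. $|p(x+v)-p(x)|\le2N_p(x)\max\{\Lambda|v|,(\Lambda|v|)^d\}$.
4. If $x$ is nonsingular for $p$ and $|\hat p(x)|\le1/10$, then $|\nabla\hat p(x)|\ge\Lambda/2$.

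*Proof.* Let $Q=(\Lambda^{-j}\nabla^jp)_{j\le d}$, so that $N=N_p=|Q|$. Differentiation shifts the index $j$, which gives $\|DQ\|\le\Lambda N$ and $\|D^2Q\|\le\Lambda^2N$. Hence $u=\log N$ satisfies $|\nabla u|\le\Lambda$. Also
$$\nabla^2u=(DQ^{\top}DQ+Q\cdot D^2Q)/N^2-2\nabla u\otimes\nabla u$$
has norm at most $4\Lambda^2$. Next,
$$\nabla\hat p=\frac{\nabla p}{N}-\hat p\,\nabla u,\qquad\nabla^2\hat p=\frac{\nabla^2p-\nabla p\otimes\nabla u-\nabla u\otimes\nabla p}{N}+\hat p\,(\nabla u\otimes\nabla u-\nabla^2u),$$
and item 2 follows. Item 3 is Taylor's formula together with $\|\nabla^jp\|\le\Lambda^jN$. In item 4 the hypotheses give $|\nabla p|\ge0.7\Lambda N$, so $|\nabla\hat p|\ge0.7\Lambda-0.1\Lambda$. ∎

## 6 Gaussian anticoncentration near the boundary

Let $K=C_1\cap\dots\cap C_m$ be a convex program, where $C_i=\{t_i\ge0,\ p_i\le0\}$. Let $M$ be the maximum of the normalizations of the $2m$ polynomials $p_i$ and $-t_i$. Then $K=\{M\le0\}$.

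**Theorem 6.1.** With $\tau$ as in Section 4.1, and $\Lambda$ at least as large as the value given there, $\Pr[|M(\mathbf g)|\le\tau]=O(\delta)$.

The function $M$ is $2\Lambda$-Lipschitz and vanishes on $\partial K$. So Theorem 2.1 follows with $\rho=\tau/(2\Lambda)$, after rescaling $\delta$.

### 6.1 Anticoncentration of a maximum

**Lemma 6.2.** Let $\Lambda\ge1$. Let $f_1,\dots,f_m$ be $C^2$ functions with $|\nabla f_i|\le2\Lambda$ and $\|\nabla^2f_i\|\le8\Lambda^2$, and let $F=\max_if_i$. For every $\tau>0$,
$$\Pr\big[|F|\le\tau,\text{ and }|\nabla f_i|\ge\Lambda/2\text{ whenever }f_i=F\big]\le256\,\tau\log(4m).$$

*Proof.* We first bound $Lf_i$ by a change of variables, as in [Ram74]. Let $f=f_i$ and $\theta=\pm1/(16\Lambda^2)$. The map $x\mapsto x+\theta\nabla f(x)$ is a diffeomorphism because $\|\theta\nabla^2f\|\le1/2$. Therefore
$$1=\mathbf E\big[\det(I+\theta\nabla^2f)\,e^{-\theta\,\mathbf g\cdot\nabla f-\theta^2|\nabla f|^2/2}\big].$$
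Since $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, the determinant is at least $e^{\theta\Delta f-1/4}$. Also $\theta^2|\nabla f|^2/2\le1/128$. Hence $\mathbf Ee^{\theta Lf}\le2$ for both signs of $\theta$, and Jensen's inequality gives
$$\mathbf E\max_i|Lf_i|\le16\Lambda^2\log(4m).\tag{1}$$

Choose a $C^2$ function $\varphi$ with $\mathbf 1_{[-\tau,\tau]}\le\varphi''\le\mathbf 1_{[-2\tau,2\tau]}$ and $0\le\varphi'\le4\tau$. Let $F_\beta=\beta^{-1}\log\sum_ie^{\beta f_i}$ and $\pi_i=e^{\beta(f_i-F_\beta)}$. Then
$$LF_\beta=\sum_i\pi_iLf_i+\beta\Big(\sum_i\pi_i|\nabla f_i|^2-\Big|\sum_i\pi_i\nabla f_i\Big|^2\Big)\ge-\max_i|Lf_i|.$$
Integration by parts gives $\mathbf E[L(\varphi\circ F_\beta)]=0$. Combining this with (1),
$$\mathbf E\big[\varphi''(F_\beta)|\nabla F_\beta|^2\big]=-\mathbf E[\varphi'(F_\beta)LF_\beta]\le64\,\tau\Lambda^2\log(4m).$$
Now let $\beta\to\infty$. We have $\nabla f_i=\nabla f_j$ almost everywhere on $\{f_i=f_j\}$. So, almost everywhere, $\nabla F_\beta$ converges to the common gradient of the maximizing functions. On the event in the lemma, the limiting integrand is at least $\Lambda^2/4$. Dominated convergence finishes the proof. ∎

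### 6.2 A weighted Bernstein inequality

**Lemma 6.3.** Let $w:\mathbb R^n\to(0,\infty)$ be such that $\log w$ is $B$-Lipschitz, where $B\ge1$. Let $p$ have degree at most $d$ and satisfy $|p|\le w$ everywhere. For $q\ge2$, put $A=400Bd^4\sqrt q$. Except with probability $d2^{-q}$,
$$\|\nabla^jp(\mathbf g)\|\le2A^jw(\mathbf g)\qquad\text{for all }1\le j\le d.$$

The proof uses the Maurey–Pisier rotation [Pis86]. Unweighted Gaussian inequalities of this kind are studied in [EI20].

*Proof.* Let $Q$ be a polynomial map of degree at most $d$ into a Euclidean space, and let $2\le r\le3q$. We claim that
$$\big\|\,\|DQ\|/w\,\big\|_r\le A\,\big\|\,|Q|/w\,\big\|_{r(1+1/d)}.\tag{2}$$

Let $\mathbf g,\mathbf g'$ be independent standard Gaussians, and put
$$\mathbf g_u=\frac{(1-u^2)\mathbf g+2u\,\mathbf g'}{1+u^2}.$$
This is a rotation through the angle $\theta=2\arctan u$, so $\mathbf g_u\sim\gamma$. The function $P(u)=(1+u^2)^dQ(\mathbf g_u)$ is a polynomial of degree at most $2d$, and $P'(0)=2DQ(\mathbf g)\mathbf g'$.

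Put $\lambda=r(d+1)$ and $h=1/(2B\sqrt\lambda)$. Write $\mathrm{avg}$ for the average over $u\in[-h,h]$. Expand $P$ in Legendre polynomials on this interval. The $j$-th coefficient has norm at most $(2j+1)\,\mathrm{avg}|P|$. By Bernstein's inequality, the $j$-th basis polynomial has derivative at most $j/h$ in magnitude at 0. Thus $|P'(0)|\le3(2d)^3h^{-1}\mathrm{avg}|P|$. Since $(1+h^2)^d\le e$,
$$|DQ(\mathbf g)\mathbf g'|\le33d^3h^{-1}\,\mathrm{avg}\,|Q(\mathbf g_u)|.\tag{3}$$

Along the rotation, the angular velocity vector is a standard Gaussian independent of the position. Write $\log w(\mathbf g_u)-\log w(\mathbf g)$ as an integral along the arc, after mollifying $\log w$ if necessary. Jensen's inequality then gives
$$\mathbf E\big[(w(\mathbf g_u)/w(\mathbf g))^\lambda\big]\le e^{\lambda^2\theta^2B^2/2}.$$
Since $|\theta|\le2h$, this implies $\|w(\mathbf g_u)/w(\mathbf g)\|_\lambda\le e^{1/2}\le2$.

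Divide (3) by $w(\mathbf g)$ and take $L^r$ norms. On the left, $\mathbf E_{\mathbf g'}|DQ\,\mathbf g'|^r\ge\|DQ\|^r$ because $r\ge2$. On the right, apply Minkowski's inequality and then Hölder's inequality with $\frac1r=\frac1{r(1+1/d)}+\frac1\lambda$. This proves (2), since $66d^3/h=132Bd^3\sqrt\lambda\le A$.

Apply (2) successively to $\nabla^{j-1}p,\dots,\nabla p,p$, starting from $r=q$. The exponent never exceeds $eq$, and $|p|/w\le1$. Hence $\big\|\,\|\nabla^jp\|/w\,\big\|_q\le A^j$. A moment bound and a union bound over $j$ complete the proof. ∎

### 6.3 Convex constraints are almost never singular

The next lemma is a form of Wilhelmsen's inequality [Wil74].

**Lemma 6.4.** Let $\Omega$ be a convex set containing a closed ball of radius $r$. Let $p$ have degree at most $d$, with $|p|\le1$ on $\Omega$. Then $\|\nabla^jp\|_{\rm op}\le(2d^2/r)^j$ on $\Omega$.

*Proof.* Let $y$ be the center of the ball, let $x\in\Omega$, and let $v$ be a unit vector. Markov's inequality on the segments from $x$ to $y\pm rv$ gives $|\nabla p(x)\cdot(y\pm rv-x)|\le2d^2$. Subtracting yields $|\partial_vp(x)|\le2d^2/r$. Now repeat the argument for the polynomial $\partial_vp$. ∎

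**Proposition 6.5.** Let $C=\{t\ge0,\ p\le0\}$ be a convex constraint of degree $d$ with $\gamma(C)\ge\delta$, and write $a=\nabla t$. Let $\tau$ and $\Lambda$ be as in Theorem 6.1. Outside a set of measure at most $\delta/m$, every $x$ with $t(x)\ge\tau|a|$ is nonsingular for $p$.

*Proof.* **Deep points.** Choose $E=O(d/\delta)$, with $E\ge1$, so that Fact 3.2 fails for each of $p$ and $t$ with probability at most $\delta/4$. Let $D$ consist of the points of $C$ where $p$ and $t$ are nonzero and both satisfy the conclusion of Fact 3.2. Then $\gamma(D)\ge\delta/2$.

Put $r=1/(2E)$. For $y\in D$ and $|v|\le r$, Taylor's formula gives $|p(y+v)-p(y)|\le(e^{1/2}-1)|p(y)|$, and likewise for $t$. So $p<0$ and $t>0$ on the closed ball $\mathrm{Ball}(y,r)$. By Fact 3.1, all $x$ outside a set of measure $\delta/(2m)$ lie within distance
$$R=2\sqrt{\log(4m/\delta^2)}$$
of some $y\in D$.

**Directional derivatives.** Fix such a pair $x,y$ with $t(x)\ge\tau|a|$, and note that $t(x)>0$. Let $c=p/t^s$ be the convex function of Definition 1.1. On the convex hull of $x$ and $\mathrm{Ball}(y,r)$ we have $t>0$, and convexity gives $c\le\max\{c(x),0\}$.

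Shrink this hull toward $x$ by the factor $\theta=\tau/(2Rd)$, and call the result $\Omega$. It lies inside both the hull and $\mathrm{Ball}(x,\tau/d)$, and it contains a ball of radius $\theta r$. On $\Omega$, the tangent plane at $x$ bounds $c$ from below. Therefore
$$|c|\le|c(x)|+(\tau/d)|\nabla c(x)|\qquad\text{on }\Omega.$$
We also have $t(x)^s|\nabla c(x)|\le|\nabla p(x)|+(d/\tau)|p(x)|$. Finally, $t\le(1+1/d)\,t(x)$ on $\Omega$, so $t^s\le e\,t(x)^s$ there. Together these give
$$\sup_\Omega|p|\le6H,\qquad\text{where }H=|p(x)|+|\nabla p(x)|.$$

Put $B=4d^2/(\theta r)$, and define on all of $\mathbb R^n$
$$w=\sum_{j=0}^dB^{-j}\|\nabla^jp\|_{\rm op}.$$
Lemma 6.4 gives $w(x)\le12H$.

**Full tensors.** Everywhere, $w>0$ and $|p|\le w$. The local slope of $\|\nabla^jp\|_{\rm op}$ is at most $\|\nabla^{j+1}p\|_{\rm op}$, so $\log w$ is $B$-Lipschitz. Apply Lemma 6.3 with $q=\log_2(2dm/\delta)$. Outside a further set of measure $\delta/(2m)$, we get $\|\nabla^jp(x)\|\le24A^jH$ for all $j\ge1$.

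Here $B=O(d^4\ell^{3/2}/\delta^2)$ and $A=O(d^8\ell^2/\delta^2)$. So $\Lambda\ge48A^2$ when $c_1$ is large enough. Consequently
$$\sum_{j\ge2}\Lambda^{-2j}\|\nabla^jp(x)\|^2\le2304\,(A/\Lambda)^4\big(p(x)^2+|\nabla p(x)|^2\big)\le\frac{p(x)^2+|\nabla p(x)|^2}{\Lambda^2}.$$
Adding the terms $j=0$ and $j=1$ shows that $x$ is nonsingular. ∎

### 6.4 Proof of Theorem 6.1

Suppose first that $\gamma(C_i)<\delta$ for some $i$. Take $E$ as in the last proof, so that $\Lambda\ge2E$. Except with probability $\delta/2$, Fact 3.2 shows that the normalizations of both $p_i$ and $-t_i$ have magnitude above $1/2$. In that case $M\le\tau$ forces $\mathbf g\in C_i$. Hence $\Pr[|M|\le\tau]\le3\delta/2$.

Now suppose that every $C_i$ has measure at least $\delta$, and write $a_i=\nabla t_i$. If $a_i=0$, then $t_i$ is a positive constant, so $t_i\ge\tau|a_i|$ always holds. Let $F=\max(-t_i/|a_i|)$, where the maximum is over the indices with $a_i\neq0$; if there are none, the following case is empty.

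The inequality $M\le\tau$ implies $t_i\ge-2\tau|a_i|/\Lambda\ge-\tau|a_i|$ for every $i$, and hence $F\le\tau$. So if $M\le\tau$ and some $t_i<\tau|a_i|$, then $|F|\le\tau$. By Lemma 6.2 at scale 1, this has probability $O(\tau\ell)=O(\delta)$.

It remains to consider the event that $|M|\le\tau$ and $t_i\ge\tau|a_i|$ for all $i$. By Proposition 6.5 and a union bound, we may discard probability $\delta$ and assume that $\mathbf g$ is nonsingular for all $2m$ polynomials. By Lemma 5.1(4), every normalized polynomial attaining the maximum then has gradient of norm at least $\Lambda/2$. Lemmas 5.1(2) and 6.2 bound the probability of this by $256\tau\log(8m)=O(\delta)$. ∎

## 7 Fooling systems with a margin

This section does not use convexity. It adapts the wave argument of [DK26] to arbitrary subsets of the robust regions, with small enough error to combine many constraints.

**Theorem 7.1.** Let $p_1,\dots,p_m$ be nonzero polynomials of degree at most $d$. Let $\Lambda\ge1$ and $0<\tau\le1/2$, and put $M=\max_i\hat p_i$ and $K=\{M\le0\}$. For some
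$$k=O\Big(\Big(\frac{d\Lambda}{\tau}\log\frac{md\Lambda}{\tau\delta}\Big)^2\Big),$$
every $(k,\delta)$-dominated $\mathbf X$ satisfies
$$|\Pr[\mathbf X\in K]-\gamma(K)|\le\Pr[|M(\mathbf g)|\le\tau]+4\delta.$$

Write $\|f\|_{\mathbf X}=\mathbf E[f(\mathbf X)^2]^{1/2}$, and define $\|f\|_\gamma$ likewise.

### 7.1 Leakage across one constraint

Let $\eta=\delta/m$ and $\rho=\tau/(8\Lambda)$. Let $q$ be an integer equal to a large constant times $\log(md\Lambda/(\tau\delta))$, and let $r=dq+1$. Let $\mathbf U$ have density proportional to $(\sin(u/\rho)/(u/\rho))^{2r}$, and define
$$Wf=\mathbf E[V_{\mathbf U}f].$$
The characteristic function of $\mathbf U$ is supported on $[-2r/\rho,2r/\rho]$. So $Wf$ is a polynomial of degree at most $(2r/\rho)^2$. Also, $W$ is a contraction of $L^2(\gamma)$, and $W1=1$. We take $k=dq+\lceil(2r/\rho)^2\rceil$.

We have $\int|u|^{dq}(\sin u/u)^{2r}du\le4$. Restricting to $|u|\le1/\sqrt r$ shows that $\int(\sin u/u)^{2r}du\ge4/(3\sqrt r)$. Hence
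$$\mathbf E\big[\max\{1,|\mathbf U|/\rho\}^{dq}\big]\le4\sqrt r.\tag{4}$$

**Lemma 7.2.** Let $p\ne0$ have degree at most $d$, and let $S\subseteq\{\hat p\le-\tau\}$ be measurable. If $\mathbf X$ is $(k,\delta)$-dominated, then $\|\mathbf 1_{\{p\ge0\}}W\mathbf 1_S\|_{\mathbf X}\le\eta$.

*Proof.* By Lemma 5.1(1) and Fact 3.1, $\log N_p$ lies in an interval of length $O(\Lambda\sqrt{\log(2/\eta)})$ outside a set of measure $\eta^2/8$. On $S$ we have $\tau N_p\le|p|\le N_p$. We can therefore split $S$ into a set $S_0$ of measure at most $\eta^2/8$ and
$$J=O\big(\Lambda\sqrt{\log(2/\eta)}+\log(1/\tau)\big)$$
further pieces. On each such piece $S'$, we have $-2a\le p\le-a$ for some $a>0$. Domination gives $\|W\mathbf 1_{S_0}\|_{\mathbf X}\le\eta/2$.

Fix a piece $S'$ and put $\psi=1+p/(2a)$. On $S'$ we have $0\le\psi\le1/2$ and $N_p\le2a/\tau$. By Lemma 5.1(3), at every point within distance $|u|$ of $S'$,
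$$|\psi|\le\tfrac12+\tfrac2\tau\max\{\Lambda|u|,(\Lambda|u|)^d\}\le\tfrac34\max\{1,|u|/\rho\}^d.$$
By Fact 3.3, $V_u\mathbf 1_{S'}$ is supported on such points, and its $L^2(\gamma)$ norm is at most 1. Minkowski's inequality and (4) now give
$$\|\psi^qW\mathbf 1_{S'}\|_\gamma\le4\sqrt r\,(3/4)^q.$$
The polynomial $\psi^qW\mathbf 1_{S'}$ has degree at most $k$, and $\psi\ge1$ wherever $p\ge0$. Domination therefore yields
$$\|\mathbf 1_{\{p\ge0\}}W\mathbf 1_{S'}\|_{\mathbf X}\le6\sqrt r\,(3/4)^q.$$
By the choice of $q$, this is at most $\eta/(2J)$. Summing over the pieces proves the lemma. ∎

### 7.2 Proof of Theorem 7.1

Let $I=\{M<-\tau\}$, $O=\{M>\tau\}$ and $\beta=\gamma(\{|M|\le\tau\})$.

The identity $1=W\mathbf 1_I+W\mathbf 1_{I^c}$ is between polynomials, so it holds everywhere. Every point outside $K$ has some $p_i\ge0$, and $I\subseteq\{\hat p_i\le-\tau\}$ for every $i$. By Lemma 7.2 and domination,
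$$\Pr[\mathbf X\notin K]^{1/2}\le\sum_i\|\mathbf 1_{\{p_i\ge0\}}W\mathbf 1_I\|_{\mathbf X}+\|W\mathbf 1_{I^c}\|_{\mathbf X}\le\delta+\sqrt{(1+\delta)\gamma(I^c)}.$$
Squaring gives $\Pr[\mathbf X\notin K]\le\gamma(I^c)+4\delta\le\gamma(K^c)+\beta+4\delta$.

For the other direction, partition $O$ into sets $S_1,\dots,S_m$ according to the first index $i$ with $\hat p_i>\tau$. Then $1=\sum_iW\mathbf 1_{S_i}+W\mathbf 1_{O^c}$. Since $K\subseteq\{p_i\le0\}$, Lemma 7.2 applied to $-p_i$ and $S_i$ gives
$$\Pr[\mathbf X\in K]^{1/2}\le\sum_i\|\mathbf 1_{\{p_i\le0\}}W\mathbf 1_{S_i}\|_{\mathbf X}+\|W\mathbf 1_{O^c}\|_{\mathbf X}\le\delta+\sqrt{(1+\delta)\gamma(O^c)}.$$
Hence $\Pr[\mathbf X\in K]\le\gamma(K)+\beta+4\delta$. ∎

**Remark 7.3.** Taking $\mathbf X=\mathbf g$, the same estimates show that $\|W\mathbf 1_I-\mathbf 1_K\|_\gamma\le2\delta+\sqrt\beta$. By Theorem 6.1 and polynomial regression [KKMS08], convex programs are therefore agnostically learnable under $\gamma$ in time $n^{\mathrm{poly}(d,\log m,1/\delta)}$.

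## 8 Proof of Theorems 1.2 and 1.3

Use the parameters of Section 4.1, and apply Theorem 7.1 to the $2m$ polynomials that define $K$. By Theorem 6.1, every $(k,\delta)$-dominated vector fools $K$ with error $O(\delta)$. A distribution that matches Gaussian moments up to degree $2k$ is $(k,\delta)$-dominated, and by Lemma 4.1 so is the output of our generator. Rescaling $\delta$ by a constant proves both theorems. ∎

We close with two extensions.

**A few nonconvex constraints.** We may add $m'$ arbitrary polynomial inequalities of degree $d$, at a cost polynomial in $m'$. Enlarge $\Lambda$ to at least a large constant times $dm'/\delta$. By Fact 3.2, except with probability $\delta$, none of the new normalized polynomials lies in $[-\tau,\tau]$. Theorem 6.1 still covers the convex constraints, and Theorem 7.1 applies to the whole system.

**Low-dimensional convex constraints.** We may also allow each constraint to be any closed convex set that depends on at most $D$ linear forms, at a cost polynomial in $D$. This covers linear matrix inequalities of size $s$, with $D\le s^2$.

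To see this, view such a set $C$ inside $\mathbb R^D$. Cover a ball of radius $O(\sqrt{D+\log(m/\delta)})$ by grid cubes of side $\delta/(m\,\mathrm{poly}(D))$. Let $P^-$ be the convex hull of the cubes contained in $C$. Let $P^+$ be the intersection of one separating halfspace for each cube disjoint from $C$. Then $P^-\subseteq C\subseteq P^+$, and both polytopes have at most $\exp(\mathrm{poly}(D)\log(m/\delta))$ facets.

Their difference lies outside the ball or in cubes that meet $\partial C$. By Ball's bound of $4D^{1/4}$ on the Gaussian surface area of convex sets [Bal93], it has measure at most $\delta/m$. The program is thus sandwiched between two convex programs whose measures differ by at most $\delta$, and our generator fools both.
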